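# GENERALIZED BOOTSTRAP FOR ESTIMATING EQUATIONS IN NEARLY LINEAR DIMENSION

Claude

*Autonomous unpublished manuscript*

We determine how fast the dimension $p$ may grow in the generalized bootstrap for smooth estimating equations with i.i.d. data. A scheme whose weights have variance $\sigma_n^2$ is consistent for linear contrasts in all such models if and only if $|\sigma_n-1|pn^{-1/2}+p^2n^{-3/2}\to0$. Extrapolation over subsample sizes, followed by a centered bootstrap, gives valid root-$n$ inference up to $p=n/(\log n)^A$, where $A$ depends only on the smoothness and tail index of the model. A lower bound shows that no method avoids the loss of a power of $\log n$.

**1. Introduction.** Many estimators are roots of estimating equations, and often the number of equations is not small compared with the sample size. The bias of the root can then exceed its standard deviation. In this paper we find when resampling the equations remains valid, and how to repair it when it does not.

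The framework is as follows. Let $Z_1,\dots,Z_n$ be i.i.d. copies of $Z$. Let $\phi(z,\beta)\in\mathbb R^p$, $\beta\in\mathbb R^p$, satisfy $E\phi(Z,\beta_0)=0$, and let $c$ be a unit vector. All of these may depend on $n$. The target is $c^T\beta_0$, and the estimator $\hat\beta_n$ solves

$$\sum_{i=1}^n\phi(Z_i,\beta)=0.\tag{1.1}$$

The *generalized bootstrap* (GBS) of Chatterjee and Bose (2005) draws exchangeable weights with mean 1 and variance $\sigma_n^2$, and obtains $\hat\beta_B$ from

$$\sum_{i=1}^nw_i\phi(Z_i,\beta)=0.\tag{1.2}$$

Their Theorem 3.5 proves consistency of the GBS in increasing dimension. With standard normal covariates, their condition (3.19) requires $p=o(n^{1/2})$ for least squares, and their condition (3.21) requires $p=o(n^{1/4})$ for logistic regression.

The widest range we know of for general estimating equations is that of Lin, Su, Mou, Ding and Wainwright (2024). They show that the jackknife gives valid inference for $p$ up to $n^{2/3}$, apart from logarithms. Cattaneo, Jansson and Ma (2019) had treated two-step estimators with $p=O(n^{1/2})$.

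More is known for least squares. Mammen (1993) obtained the range $p=o(n^{3/4})$ for the paired bootstrap. Chang, Kuchibhotla and Rinaldo (2023) reached $n^{2/3}$ by an explicit bias correction. Chang and Kuchibhotla (2026) reached $p\log^2n=o(n)$ through a theory of smooth functions of a mean; see also Koltchinskii and Li (2023). That theory needs a preliminary estimate of the mean that is accurate in norm. This is an obstacle for nonlinear equations. In a nonlinear regression, a single observation contributes a term of norm about $p^{(d+1)/2}/n$ to the sample average of the $d$th derivative of $\phi$.

In Section 2 we give conditions and examples. In Section 3.1 we expand the root of (1.2) to order $\log n$ without controlling these norms. In Section 3.2 we deduce that the GBS is consistent in all regular models exactly when

$$|\sigma_n-1|\,\frac{p}{n^{1/2}}+\frac{p^2}{n^{3/2}}\to0.\tag{1.3}$$

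So Mammen's exponent $3/4$ holds for nonlinear equations, with Efron's weights or with Bayesian weights, and no weights in our class improve on it.

In Section 3.3 we combine the bootstrap means of $K$ subsampling schemes. The exact range then becomes $p=o(n^{1-1/(2K)})$. For the ordinary jackknife this is $p=o(n^{3/4})$. With $K=\lceil\log n\rceil$ we obtain valid inference for $p\le n/(\log n)^A$, using only a solver for (1.2). In Section 3.4 we show that this range is optimal apart from the value of $A$.

We assume i.i.d. data, derivatives and moments of all orders, and $\sigma_n$ bounded away from $0$ and $\infty$. Thus our theorems do not contain the martingale or $m$-out-of-$n$ cases of Chatterjee and Bose. Remarks 2 and 4 show that the results are false for martingale arrays, and false with only three derivatives. For least squares, Chang and Kuchibhotla (2026) have a better logarithmic factor under weaker moment conditions. Our gain over their work is the passage to general nonlinear equations.

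**2. Weights and models: conditions and examples.** We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_q$ for the $L_q$ norm, and $e_1,\dots,e_p$ for the coordinate vectors. Generic constants $C$ do not depend on $n$, and inequalities are asserted for large $n$. Put $N=\lceil\log n\rceil$. A sequence is *negligible* if it is $O(n^{-a})$ for every $a$. Note that $\varepsilon_n^N$ is negligible whenever $\varepsilon_n\to0$.

2.1. *Conditions on the weights.* The weights are nonnegative, exchangeable and independent of the data. The symbols $\mathbf P_B$, $\mathbf E_B$ and $\mathrm{Var}_B$ are conditional on the data. Let $w_{(i)}$ be the ordered weights, and let $\bar w_i=Ew_{(i)}$.

W (Conditions on weights):

$$\sum_iw_i=n,\qquad\liminf\sigma_n>0,\tag{2.1}$$

$$\sup_nE\exp(tw_1)<\infty\quad\text{for some }t>0,\tag{2.2}$$

$$E\Big(\sum_i|w_{(i)}-\bar w_i|\Big)^2=O(n).\tag{2.3}$$

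Normalizing the sum does not change the roots of (1.2). Call a vector $w$ *admissible* if $0\le w_i\le N^2$ and $\sum w_i=n$. By (2.2), $\bar w$ is admissible, and the random $w$ is inadmissible with negligible probability.

Put $M_r(w)=n^{-1}\sum w_i^r$. Jensen's inequality gives $M_r(\bar w)\le Ew_1^r=O(1)$ for fixed $r$, and (2.3) gives

$$E|M_2(w)-M_2(\bar w)|=O(N^2n^{-1/2}),\qquad M_2(\bar w)=1+\sigma_n^2+O(N^2n^{-1/2}).\tag{2.4}$$

2.2. *Examples of weights.* Suppose $E(\sum|w_i-\zeta_i|)^2=O(n)$, where the $\zeta_i\ge0$ are i.i.d. with a fixed distribution function $H$ having an exponential tail. Then (2.3) holds. Indeed, for an independent copy $\zeta'$, the sum $\sum|\zeta_{(i)}-\zeta'_{(i)}|$ is $n$ times the $L_1$ distance between the two empirical distribution functions. Its $L_2$ norm is therefore at most $(2n)^{1/2}\int\{H(1-H)\}^{1/2}$. Sorting does not increase $\ell_1$ distances, so Jensen's inequality gives (2.3).

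The following schemes satisfy W.

(a) *Efron's bootstrap* has multinomial weights and $\sigma_n^2=1-1/n$. Obtain $\zeta$ by making a Poisson$(n)$ number of draws in place of $n$.

(b) *Normalized i.i.d. weights* are $w_i=n\zeta_i/\sum\zeta_j$ with $E\zeta_i=1$, so that $\sum|w_i-\zeta_i|=|n-\sum\zeta_j|$. Exponential $\zeta_i$ give the Bayesian bootstrap, with $\sigma_n^2=(n-1)/(n+1)$. Uniform$(0.5,1.5)$ variables give $\sigma_n^2\to1/12$.

(c) *Subsampling of size $m$*, or the delete-$(n-m)$ jackknife, puts weight $n/m$ on a uniformly chosen set of $m$ indices. The ordered weights are nonrandom and $\sigma_n^2=n/m-1$. Condition W holds if $m/n$ stays away from 0 and 1.

2.3. *Conditions on the model, with examples.* Let $\phi$ be infinitely differentiable in $\beta$, with $d$th derivative $D^d\phi$. Put

$$J=E\,D\phi(Z,\beta_0),\qquad\ell_i=-c^TJ^{-1}\phi(Z_i,\beta_0),\qquad s_n^2=E\ell_1^2.$$

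Fix $\gamma\ge1$. A sequence of models is *regular* if there are a constant $L\ge1$ and norms $\nu(z,\cdot)\ge|\cdot|$ on $\mathbb R^p$ such that, for all $d\ge0$, $q\ge2$ and nonrandom unit vectors $u,v_1,\dots,v_d$,

$$E\phi(Z,\beta_0)=0,\qquad\|J^{-1}\|\le L,\qquad s_n\ge1/L,\tag{2.5}$$

$$\|\nu(Z,u)\|_q\le(Lq)^\gamma,\tag{2.6}$$

$$\Big\|\sup_{\nu(Z,x)\le1}\big|u^TD^d\phi(Z,\beta_0+x)[v_1,\dots,v_d]\big|\Big\|_q\le\{Lq(d+1)\}^{\gamma(d+1)},\tag{2.7}$$

and, for all nonnegative weights,

$$\text{a root of (1.2) with nonsingular Jacobian is its only root.}\tag{2.8}$$

Condition (2.8) serves only to identify the root. It holds for linear equations and for gradients of convex losses.

We set $\hat\beta_n=0$ if (1.1) has no unique root. We set $\hat\beta_B=\hat\beta_n$ unless (1.2) has a unique root and that root is within distance 1 of $\hat\beta_n$. These exceptional events will have negligible probability.

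EXAMPLE 2.1. *Regression, possibly misspecified.* Let $\phi=Xg(Y,X^T\beta)$, with $g$ nondecreasing in its second argument. Assume (2.5), $\|u^TX\|_q\le Cq^{1/2}$ for unit $u$, and

$$\Big\|\sup_{|t|\le1}|\partial_t^dg(Y,X^T\beta_0+t)|\Big\|_q\le\{Cq(d+1)\}^{d+1}.$$

By Hölder's inequality the model is regular, with $\gamma=2$ and $\nu(Z,x)=|x|+|X^Tx|$. This covers least squares with subexponential errors, and Poisson regression with bounded $X^T\beta_0$ and subexponential $Y$. By Cauchy's estimates it also covers logistic and pseudo-Huber regression.

EXAMPLE 2.2. *A function of a normal mean.* Let $Z=(X,\xi)$, with $X\sim\mathcal N(\mu_0,I_{p-1})$ and $\xi\sim\mathcal N(0,1)$ independent. For a known $f$, put

$$\beta=(\mu,\theta),\qquad\phi=(\mu-X,\ \theta-f(\mu)-\xi),\qquad c=e_p.$$

Then $c^T\beta_0=f(\mu_0)$, $s_n\ge1$, $\|J^{-1}\|\le1+|\nabla f(\mu_0)|$, and the root is unique. The model is regular, with $\nu=|\cdot|$, if $\|D^df(\mu)\|\le C^{d+1}(d!)^\gamma$ for $d\ge1$ and $|\mu-\mu_0|\le1$. In particular, $\mu_0=0$ and $f(\mu)=|\mu|^{2r}$ give a regular model for every $\gamma$ and every fixed integer $r\ge1$.

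**3. Main results.** In Sections 3.1–3.3 the model is regular and

$$p\le nN^{-400\gamma}.\tag{3.1}$$

The constant 400 has not been optimized. Put

$$\lambda=N^{10\gamma},\qquad\delta=(p/n)^{1/2},\qquad\rho=\lambda^4\delta^{1/2}.$$

Then (3.1) gives $\rho\le\lambda^{-6}$.

3.1. *An expansion of the weighted root.* Here $w$ is nonrandom. We expand the root over rooted trees, a device familiar from Butcher (1963) and used for moment conditions by Bonhomme, Jochmans, Newey and Weidner (2026). The main task is to bound each term using only the directional moments (2.7).

*Notation for Section* 3.1. Let $\psi(z,x)=J^{-1}\phi(z,\beta_0+x)$ and $\Psi(x)=n^{-1}\sum w_i\psi(Z_i,x)$. Define

$$S_d(z)[u,v_1,\dots,v_d]=-\frac1{d!}u^TD^d\psi(z,0)[v_1,\dots,v_d]+\mathbf 1\{d=1\}\,u^Tv_1,$$

$$R_d(z)[u,v_1,\dots,v_d]=\sup_{\nu(z,x)\le1}\big|u^TD^d\psi(z,x)[v_1,\dots,v_d]\big|.$$

Let $A_d=n^{-1}\sum w_iS_d(Z_i)$, and write $A_d[v_1,\dots,v_d]$ for the vector obtained by leaving the first argument free. If $\sum w_i=n$, the Taylor series of $\Psi$ at 0 is $x-\sum_{d\ge0}A_d[x,\dots,x]$.

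For a form $S$, let $[S]_q$ be the supremum of $\|S(Z)[u_1,u_2,\dots]\|_q$ over nonrandom unit vectors. By (2.5) and (2.7),

$$ES_0(Z)=0,\qquad ES_1(Z)=0,\qquad\max([S_d]_{N^5},[R_d]_{N^5})\le\lambda^{d+1}\quad(d\le N).\tag{3.2}$$

A *diagram* $G$ is a finite tree in which each vertex $v$ carries a form $S_{d_v}$ with $d_v<N$. The edges at $v$ are attached to distinct arguments of that form. Every other argument is either filled with a nonrandom unit vector or left free. Let $k$ be the number of vertices, and let $l=\sum(d_v+1)$. Let $\kappa$ be the number of *centered* vertices, those with $d_v\le1$.

The value $G(z_1,\dots,z_k)$ is obtained by putting a coordinate vector on each edge, multiplying the forms $S_{d_v}(z_v)$, and summing over the choices of coordinate vectors. Put

$$\bar G=n^{-k}\sum_{i_1,\dots,i_k}w_{i_1}\cdots w_{i_k}G(Z_{i_1},\dots,Z_{i_k})=\sum_\pi U_\pi(w).$$

Here $\pi$ runs over the partitions of the vertex set, and $U_\pi$ collects the terms in which $i_v=i_{v'}$ exactly when $v$ and $v'$ are in the same block. If $\pi$ has $V$ blocks $\alpha$, let

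$$\omega_\pi(w)=n^{-V}\sum_{(i_\alpha)\text{ distinct}}\ \prod_{\alpha\in\pi}w_{i_\alpha}^{|\alpha|}.$$

LEMMA 3.1. *Let $G$ have no free argument. Let $0\le w_i\le N^2$, $q\ge2$ and $\Pi=\prod_v[S_{d_v}]_{kq}$. Then $EU_\pi(w)=\omega_\pi(w)t_\pi$, where $t_\pi$ does not depend on $w$, and*

$$|t_\pi|\le\Pi\,(p/n)^{k-V},\qquad t_\pi=0\ \text{ unless }\ \kappa\le2(k-V).\tag{3.3}$$

*Moreover,*

$$\|U_\pi-EU_\pi\|_q\le(4N^2kq^{1/2})^k\,\Pi\,n^{-1/2}\delta^{\kappa-1}.\tag{3.4}$$

PROOF. Each block $\alpha$ carries the tensor $\bigotimes_{v\in\alpha}S_{d_v}(Z_{i_\alpha})$, and different blocks are independent. Split each tensor into its mean and its centered part. The summand $G$ becomes $\sum_{\pi'\subset\pi}H_{\pi'}$, where $\pi'$ is the set of blocks whose centered part is taken. Let $r$ be the number of blocks in $\pi'$. Then $H_{\pi'}$ depends on $r$ observations and has mean zero in each, given the others.

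If a centered vertex forms a block by itself, then $H_{\pi'}=0$ unless that block is in $\pi'$. At most $2(k-V)$ vertices lie in larger blocks. Hence

$$H_{\pi'}=0\quad\text{unless}\quad\kappa\le r+2(k-V).\tag{3.5}$$

We claim that

$$\|H_{\pi'}\|_q\le2^r\,\Pi\,p^{k-V+(r-1)_+/2}.\tag{3.6}$$

Contract each block to a point. This gives a connected multigraph with $V$ points and $k-1$ edges. Choose a spanning tree, and fix the coordinate vectors on the other $k-V$ edges, in one of $p^{k-V}$ ways. Block $\alpha$ now carries a multilinear form $T_\alpha$ whose arguments are its edges in the spanning tree. By Hölder's inequality, $[T_\alpha]_q\le2\prod_{v\in\alpha}[S_{d_v}]_{kq}$. If $\alpha\notin\pi'$, then $T_\alpha$ is nonrandom and the factor 2 is not needed.

Root the spanning tree at a block of $\pi'$, or anywhere if $r=0$. Starting from the leaves, let $Y_\alpha$ be the vector obtained by inserting the vectors $Y_{\alpha'}$ of the children of $\alpha$ into $T_\alpha$. These vectors are independent of each other and of $T_\alpha$. So each coordinate of $Y_\alpha$ has $L_q$ norm at most

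$$[T_\alpha]_q\prod_{\alpha'}\big\||Y_{\alpha'}|\big\|_q.$$

Since $q\ge2$, the norm $\||Y_\alpha|\|_q$ is at most $p^{1/2}$ times this quantity. The factor $p^{1/2}$ is not needed if $T_\alpha$ is nonrandom, because then $|Y_\alpha|\le[T_\alpha]_q\prod|Y_{\alpha'}|$ pointwise. It is not needed at the root, where the result is a scalar. It thus occurs $(r-1)_+$ times, which proves (3.6). Taking $t_\pi=n^{V-k}H_\varnothing$ gives (3.3).

Now let $r\ge1$. The contribution of $\pi'$ to $U_\pi$ is a sum of the terms $H_{\pi'}$ over $r$ distinct indices, with nonrandom coefficients at most $N^{2k}n^{V-r-k}$. Martingale differences $\Delta_j$ satisfy

$$\Big\|\sum\Delta_j\Big\|_q^2\le(q-1)\sum\|\Delta_j\|_q^2,\qquad q\ge2$$

[Rio (2009)]. Split the sum according to the $r!$ orderings of the indices. In each part apply this inequality $r$ times, beginning with the largest index and including the observations with already fixed indices in the filtration. By (3.6), the contribution has $L_q$ norm at most

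$$r!\,(qn)^{r/2}N^{2k}n^{V-r-k}\|H_{\pi'}\|_q\le(2N^2kq^{1/2})^k\,\Pi\,n^{-1/2}\delta^{2(k-V)+r-1}.$$

Use (3.5) and $\delta\le1$, and sum over the at most $2^k$ sets $\pi'$. $\square$

LEMMA 3.2. *Let $0\le w_i\le N^2$, $k\le2N^3$, $q\ge2$ and $kq\le N^5$.*

(a) *If $G$ has no free argument, then*

$$\sum_\pi|EU_\pi|\le\tfrac12\lambda^{2l}\delta^\kappa,\qquad\sum_\pi\|U_\pi-EU_\pi\|_q\le\tfrac12\lambda^{2l}n^{-1/2}\delta^{\kappa-1}.$$

(b) *If $G$ has one free argument, then $\||\bar G|\|_q\le\lambda^{2l}\delta^\kappa$.*

(c) *If $G$ has two free arguments and $k\le N^2$, then $(E\|\bar G\|^{2N})^{1/(2N)}\le2\lambda^{2l}\delta^\kappa$.*

PROOF. There are at most $k^k$ partitions. Also $\Pi\le\lambda^l$, $k\le l$ and $4N^2k^2q^{1/2}\le12N^9\le\lambda/2$. So (a) follows from Lemma 3.1.

For (b), fill the free argument with an arbitrary unit vector to bound $|E\bar G|$. Fill it with each $e_a$ to bound $\||\bar G-E\bar G|\|_q$. This costs a factor $p^{1/2}$, and $p^{1/2}n^{-1/2}=\delta$.

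For (c), use $\|\bar G\|^{2N}\le\sum_ae_a^T(\bar G\bar G^T)^Ne_a$. Each summand is the average of the diagram formed by joining $2N$ copies of $G$ in a chain. By (a) with $q=2$, its mean is at most $(\lambda^{2l}\delta^\kappa)^{2N}$. Finally, $p^{1/(2N)}\le2$. $\square$

For an ordered rooted tree $\tau$ whose root has subtrees $\tau_1,\dots,\tau_d$, $d\ge0$, define recursively $F_\tau=A_d[F_{\tau_1},\dots,F_{\tau_d}]$. This is the average of a diagram with one free argument. If $\tau$ has $|\tau|=k$ vertices, then $l=2k-1$. Leaves outnumber the vertices with two or more children, so $\kappa\ge(k+1)/2$. There are at most $4^k$ such trees. If $k\le N^2$ and every vertex has fewer than $N$ children, Lemma 3.2(b) gives

$$\||F_\tau|\|_4\le\rho^k.\tag{3.7}$$

Our approximation to the root of $\Psi$ is

$$h=h(w)=\sum_{|\tau|\le N}F_\tau.$$

To bound Taylor remainders at $h$, we must allow for the dependence of $h$ on each $Z_i$.

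LEMMA 3.3. *Let $w$ be admissible and $d\in\{N-1,N\}$. Let $R(z)[v_1,\dots,v_d]$ be a seminorm in each $v_j$, with $[R]_{N^5}\le\lambda^{N+1}$. Then, for each $i$,*

$$E\,R(Z_i)[h,\dots,h]\le\lambda^2(16\lambda\rho)^{N-1}.$$

PROOF. Fix trees $\tau_1,\dots,\tau_d$ of size at most $N$, with $k\le N^2$ vertices in all. At each vertex write $A_{d_v}=n^{-1}w_iS_{d_v}(Z_i)+A'_{d_v}$, where $A'_{d_v}$ is computed with $w_i$ replaced by 0. Expand, and let $O$ be the set of vertices at which the first term is taken. There are $2^k$ choices of $O$. Next, expand in coordinates the vector produced at each vertex of $O$.

By subadditivity, the part of $R(Z_i)[F_{\tau_1},\dots,F_{\tau_d}]$ belonging to $O$ is bounded by a sum of $p^{|O|}$ terms of the form

$$(N^2/n)^{|O|}\,R(Z_i)[\cdots]\prod_{v\in O}\big|S_{d_v}(Z_i)[\cdots]\big|.$$

Each argument here is a coordinate vector or a vector $\bar G$, where $G$ is a connected component of the vertices outside $O$. The arguments of $G$ that lead to children in $O$ are filled with coordinate vectors. Each component occurs exactly once, and these vectors $\bar G$ do not involve $Z_i$.

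Integrate over $Z_i$ first, using Hölder's inequality and (3.2). Then integrate the product of the norms $|\bar G|$, using Hölder's inequality and Lemma 3.2(b) with $q=N^2$. The form $R$ contributes $\lambda^{N+1}$. A vertex $v\in O$ contributes $N^2\delta^2\lambda^{d_v+1}\le\lambda^{2(d_v+1)}\delta$. A component contributes its own $\lambda^{2l}\delta^\kappa$.

The forest has at most $2k$ arguments and at least $k/2$ centered vertices. Therefore

$$E\,R(Z_i)[F_{\tau_1},\dots,F_{\tau_d}]\le\lambda^{N+1}(2\rho)^k.$$

Summing over the trees gives at most $\lambda^{N+1}\{\sum_{j\ge1}(8\rho)^j\}^d\le\lambda^{N+1}(16\rho)^{N-1}$. $\square$

PROPOSITION 3.1. *Let $b(w)=Ec^Th(w)$. The following hold uniformly over admissible $w$ and $w'$.*

(a) *Outside an event of negligible probability, $|h(w)|\le1/4$, equation* (1.2) *has exactly one root, and this root is within a negligible distance of $\beta_0+h(w)$.*

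(b) $\|c^Th(w)-n^{-1}\sum w_i\ell_i-b(w)\|_2=o(n^{-1/2})$.

(c) *The function $b$ is symmetric, $b(w)=o(1)$, and $|b(w)-b(w')|\le o(1)\,n^{-1}\sum|w_i-w_i'|$.*

PROOF. (a) Each assertion in this part holds outside an event of negligible probability. Recall that $\lambda\rho\to0$.

By (2.6), Lemma 3.3 applies to $R=\prod_{j\le N}\nu(z,v_j)$. Markov's inequality and a union bound give

$$|h|\le\max_i\nu(Z_i,h)\le1/4.$$

Taylor's formula then yields

$$\Psi(h)=h-\sum_{d=0}^{N-1}A_d[h,\dots,h]+r_0,\qquad D\Psi(h)=I-\sum_{d=1}^{N-1}d\,A_d[h,\dots,h,\cdot\,]+r_1.$$

The entries of $r_0$ are bounded by $\max_iR_N(Z_i)[e_a,h,\dots,h]$, and those of $r_1$ by $\max_iR_N(Z_i)[e_a,h,\dots,h,e_{a'}]$. By Lemma 3.3 and Markov's inequality, $|r_0|$ and $\|r_1\|$ are negligible.

The sum in $\Psi(h)$ equals $\sum F_\tau$, taken over the trees whose root has fewer than $N$ subtrees, each of size at most $N$. These trees have at most $N^2$ vertices and include all trees with $|\tau|\le N$. The latter cancel $h$. By (3.7), the others have total $L_4$ norm at most $\sum_{k>N}(4\rho)^k$. So $|\Psi(h)|$ is negligible.

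The sum in $D\Psi(h)$ expands into terms $d\,A_d[F_{\tau_1},\dots,F_{\tau_{d-1}},\cdot\,]$. At most $4^k$ of these diagrams have $k$ vertices. Each has $d\le k\le N^2$, $l=2k$ and $\kappa\ge k/2$. By Lemma 3.2(c), the operator norm of the sum has $L_{2N}$ norm at most $\sum_{k\ge1}2k(4\rho)^k=o(1)$. Markov's inequality gives $\|D\Psi(h)-I\|\le1/4$.

Crude bounds now suffice. For each fixed $q$, the variables

$$\max_i\sum_a\nu(Z_i,e_a)\qquad\text{and}\qquad\max_i\sum_{a,a',a''}R_2(Z_i)[e_a,e_{a'},e_{a''}]$$

have $L_q$ norms $O(n^2)$ and $O(n^4)$. So they are at most $n^3$ and $n^5$, respectively. On the ball $|x-h|\le n^{-6}$ we therefore have $\max_i\nu(Z_i,x)\le1$, $\|D^2\Psi(x)\|\le n^5$ and $\|D\Psi(x)-I\|\le1/2$. Hence $x\mapsto x-\Psi(x)$ is a contraction of this ball into itself. Its fixed point is within $2|\Psi(h)|$ of $h$, and $D\Psi$ is nonsingular there. By (2.8) it is the only root.

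(b) The one-vertex tree contributes $n^{-1}\sum w_i\ell_i$. Fill the free argument of each other tree with $c$. By Lemma 3.2(a), their total fluctuation has $L_2$ norm at most

$$n^{-1/2}\sum_{k\ge2}4^k\lambda^4\rho^{k-1}=O(\lambda^{-2}n^{-1/2}).\tag{3.8}$$

(c) By (3.7), $b(w)=o(1)$. Lemma 3.1 gives the symmetric expression

$$b(w)=\sum_{|\tau|\le N}\sum_\pi\omega_\pi(w)\,t_{\tau,\pi},\qquad|t_{\tau,\pi}|\le\lambda^{2k}\delta^{k/2},\quad k=|\tau|.\tag{3.9}$$

On $[0,N^2]^n$ we have $|\partial\omega_\pi/\partial w_i|\le kN^{2k}/n$. For $k\le N$ we have $k^{k+1}N^{2k}\le\lambda^{2k}$. So each partial derivative of (3.9) is at most $n^{-1}\sum_{k\ge1}(4\rho)^k=o(n^{-1})$ in absolute value. $\square$

Let $\mathbf 1=(1,\dots,1)$. We always have $|\hat\beta_B-\hat\beta_n|\le1$, and $\||h|\|_4\le1$ by (3.7). Part (a) and the Cauchy–Schwarz inequality therefore show that

$$\big\|\,|\hat\beta_B-\hat\beta_n-h(w)+h(\mathbf 1)|\,\big\|_2\ \text{ is negligible, uniformly over admissible }w.\tag{3.10}$$

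3.2. *The exact range of the GBS.* The weights are random again. Put $b_n=b(\mathbf 1)$ and $b_n^*=b(\bar w)-b(\mathbf 1)$, and let

$$F_n(x)=P[n^{1/2}c^T(\hat\beta_n-\beta_0)\le x],$$

$$F_{Bn}(x)=\mathbf P_B[\sigma_n^{-1}n^{1/2}c^T(\hat\beta_B-\hat\beta_n)\le x],$$

$$F^\circ_{Bn}(x)=\mathbf P_B[\sigma_n^{-1}n^{1/2}c^T(\hat\beta_B-\mathbf E_B\hat\beta_B)\le x].$$

Let $\Phi$ be the standard normal distribution function. The first theorem shows that, throughout the range (3.1), the dimension only shifts the two laws by nonrandom amounts.

THEOREM 3.1. *Assume a regular model,* (3.1) *and W. Then*

$$c^T(\hat\beta_n-\beta_0)=n^{-1}\sum\ell_i+b_n+o_P(n^{-1/2}),\tag{3.11}$$

$$c^T(\hat\beta_B-\hat\beta_n)=n^{-1}\sum(w_i-1)\ell_i+b_n^*+r_{nB},\qquad Er_{nB}^2=o(n^{-1}).\tag{3.12}$$

*Moreover, in probability,*

$$\sup_x|F^\circ_{Bn}(x)-\Phi(x/s_n)|\to0,\qquad\frac{n\,\mathrm{Var}_B(c^T\hat\beta_B)}{\sigma_n^2s_n^2}\to1.\tag{3.13}$$

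PROOF. Proposition 3.1 with $w=\mathbf 1$ gives (3.11).

For (3.12), condition on $w$. If $w$ is admissible, use (3.10) and Proposition 3.1(b). By Proposition 3.1(c) and (2.3), replacing $b(w)$ by $b(\bar w)$ causes an $L_2$ error $o(n^{-1/2})$. Inadmissible $w$ have negligible probability, and $E(r_{nB}^2\mid w)$ is bounded. This proves (3.12).

We use the following case of the theorem of Bolthausen (1984). Let $\sum x_i=\sum y_i=0$ and $v^2=(n-1)^{-1}\sum x_i^2\sum y_i^2>0$. If the $x_i$ are permuted uniformly at random, the distribution function of $v^{-1}\sum x_iy_i$ differs from $\Phi$ by at most $Cn^{-1}v^{-3}\sum|x_i|^3\sum|y_i|^3$.

Apply this given the data and the ordered weights, with $x_i=w_i-1$ and $y_i=\ell_i-\bar\ell$, where $\bar\ell=n^{-1}\sum\ell_i$. All fixed moments of $w_1$ and $\ell_1$ are bounded. By (2.4), $v^2=n\sigma_n^2s_n^2(1+o_P(1))$, so the bound is $O_P(n^{-1/2})$. Averaging over the ordered weights gives

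$$\sup_x\Big|\mathbf P_B\Big[\sigma_n^{-1}n^{-1/2}\sum(w_i-1)\ell_i\le x\Big]-\Phi(x/s_n)\Big|\to0\quad\text{in probability}.\tag{3.14}$$

The linear term in (3.12) has bootstrap mean 0 and bootstrap variance $\sigma_n^2\sum(\ell_i-\bar\ell)^2/\{n(n-1)\}$. Since $\mathbf E_Br_{nB}^2=o_P(n^{-1})$, (3.13) follows. $\square$

THEOREM 3.2. *Let the weights satisfy W and let $p$ satisfy* (3.1). *Then*

$$\sup_x|F_{Bn}(x)-F_n(x)|\to0\quad\text{in probability}\tag{3.15}$$

*holds in every regular model if and only if* (1.3) *holds.*

REMARK 1. Efron's bootstrap, the Bayesian bootstrap and half-sampling have $\sigma_n=1+O(n^{-1})$. Their exact range is $p=o(n^{3/4})$. If $\sigma_n$ stays away from 1, as it does for Uniform$(0.5,1.5)$ weights, the exact range is $p=o(n^{1/2})$. Weights of unit variance do better because they reproduce the leading bias of $\hat\beta_n$. For Efron's weights this mechanism appears in Mammen (1993) and, for kernel methods, in Cattaneo and Jansson (2018). When $p/n$ has a positive limit, the paired bootstrap can also misjudge the spread [El Karoui and Purdom (2018)].

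PROOF OF THEOREM 3.2. Both $s_n$ and $\sigma_n$ are bounded away from 0 and $\infty$. By (3.11), (3.12), (3.14) and Lyapunov's theorem, $F_n$ and $F_{Bn}$ are uniformly close to normal distribution functions with variance $s_n^2$. The means are $n^{1/2}b_n$ and $n^{1/2}b_n^*/\sigma_n$. So (3.15) is equivalent to

$$b_n^*-\sigma_nb_n=o(n^{-1/2}).\tag{3.16}$$

Assume (1.3). Then $\rho\le n^{-1/17}$. By (3.7), the trees with $k\ge9$ contribute $O(\rho^9)=o(n^{-1/2})$ to (3.9). For the finitely many other trees, the factor $\Pi$ in (3.3), taken with $q=2$, is bounded. Also, for $w=\bar w$ or $w=\mathbf 1$,

$$\omega_\pi(w)=\prod_{\alpha\in\pi}M_{|\alpha|}(w)+O(N^{16}/n)=O(1).$$

Partitions with $V=k$ contribute nothing, because $\kappa\ge1$. Those with $V\le k-2$ contribute $O(p^2/n^2)$. A partition with $V=k-1$ consists of one pair and singletons, so its product equals $M_2(w)$. Let $B_n=O(p/n)$ be the sum of the $t_{\tau,\pi}$ with $k\le8$ and $V=k-1$. By (2.4), up to errors $O(p^2/n^2)+o(n^{-1/2})$,

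$$b_n=B_n,\qquad b_n^*=\sigma_n^2B_n,\qquad b_n^*-\sigma_nb_n=\sigma_n(\sigma_n-1)B_n.$$

This proves (3.16).

For the converse, take Example 2.2 with $\mu_0=0$ and $f=|\mu|^{2r}$. Here $J=I$, and only $S_0$ and $S_{2r}$ are nonzero. The map $A_{2r}$ ignores the last coordinate of its inputs and returns a multiple of $e_p$. So only the one-vertex tree and the star with $2r$ leaves contribute, and

$$c^Th(w)=n^{-1}\sum w_i\xi_i+\Big|n^{-1}\sum w_iX_i\Big|^{2r}.$$

Therefore

$$b(w)=M_2(w)^rQ_r,\qquad Q_r=n^{-r}E(\chi^2_{p-1})^r,\qquad\Big(\frac{p-1}n\Big)^r\le Q_r\le C\Big(\frac pn\Big)^r.\tag{3.17}$$

By (2.4) and (3.1), condition (3.16) now reads

$$n^{1/2}Q_r\{(1+\sigma_n^2)^r-1-\sigma_n\}\to0.$$

The case $r=1$ gives $|\sigma_n-1|pn^{-1/2}\to0$. Suppose $p^2n^{-3/2}$ stays away from 0 along a subsequence. Then $\sigma_n\to1$ along it. For $r=2$ the expression in braces then tends to 2, which is a contradiction. $\square$

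REMARK 2. Theorem 3.2 does not extend to martingale arrays. Let $X_i\sim\mathcal N(0,I_{p-1})$ and $\xi_i\sim\mathcal N(0,1)$ all be independent, and let

$$\phi_i=(\mu-X_i,\ \theta-X_{i-1}^T\mu-\xi_i).$$

At $\beta_0=0$ these functions are i.i.d. The weighted root has last coordinate

$$n^{-1}\sum w_i\xi_i+\Big(n^{-1}\sum w_iX_{i-1}\Big)^T\Big(n^{-1}\sum w_iX_i\Big).$$

Given $w$, the second term has mean $(p-1)n^{-2}\sum_{i<n}w_iw_{i+1}$ and variance at most $2pM_2(w)^2/n^2$. Under W, exchangeability and $\sum(w_i-1)=0$ give $E\prod_{i\le4}(w_i-1)=O(n^{-1})$. Hence $n^{-1}\sum w_iw_{i+1}\to1$ in probability. For $p=o(n)$, the sampling law is thus shifted by $pn^{-1/2}+o(1)$, and the bootstrap statistic by only $o_P(1+pn^{-1/2})$. Every scheme satisfying W fails here unless $p=o(n^{1/2})$.

3.3. *Extrapolation to nearly linear dimension.* By (3.13), the centered GBS is valid throughout (3.1). It remains to remove the shift from the point estimator.

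Choose distinct subsample sizes $m_1,\dots,m_K\le n$. Let $\hat\beta_B^{(j)}$ be the GBS estimator for subsampling of size $m_j$, and put

$$\tilde\beta_n=\sum_{j=1}^Ka_j\,\mathbf E_B\hat\beta_B^{(j)},\qquad a_j=\prod_{i\ne j}\frac{m_j}{m_j-m_i}.\tag{3.18}$$

This is the generalized jackknife of Quenouille (1956) and Schucany, Gray and Owen (1971). Koltchinskii (2022) analyzed it for functionals of high-dimensional Gaussian covariance operators. The choice $(m_1,m_2)=(n,n-1)$ gives the ordinary jackknife.

THEOREM 3.3. *Assume* (3.1), *and consider the statement*

$$n^{1/2}s_n^{-1}c^T(\tilde\beta_n-\beta_0)\xrightarrow{\mathcal D}\mathcal N(0,1).\tag{3.19}$$

(a) *Let $K$ be fixed and $m_j\ge n/Y$ for a constant $Y\ge1$. Then* (3.19) *holds in every regular model if and only if $p=o(n^{1-1/(2K)})$.*

(b) *Let $K=N$ and $m_j=\lfloor n/j\rfloor$. Then* (3.19) *holds in every regular model.*

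*Whenever* (3.19) *holds in a regular model, any weights satisfying W give*

$$\sup_x\big|F^\circ_{Bn}(x)-P[n^{1/2}c^T(\tilde\beta_n-\beta_0)\le x]\big|\to0\quad\text{in probability}.$$

REMARK 3. The asymptotic variance is the usual sandwich variance, so the correction loses no first-order efficiency. The expectations in (3.18) may be simulated. For fixed $K$ and $m_j=\lfloor n/j\rfloor$, (3.13) shows that any number of draws tending to infinity suffices. In (b), $n^4$ draws for each $j$ suffice, because $|\hat\beta_B-\hat\beta_n|\le1$ and $\sum a_j^2\le16^N=o(n^3)$ by the proof below.

PROOF OF THEOREM 3.3. Put $y_j=n/m_j$. The $a_j$ are the Lagrange coefficients for extrapolation from $y_1,\dots,y_K$ to 0. Thus $\eta_t=\sum a_jy_j^t$ satisfies $\eta_0=1$ and $\eta_t=0$ for $1\le t<K$.

In case (a), $\sum|a_j|\le Kn^{K-1}$. In case (b), $|m_j-m_i|\ge n|j-i|/(2ij)$. This gives $|a_j|\le2^{K-1}\binom Kj$ and $\sum|a_j|\le4^N$. In both cases $\sum|a_j|$ is bounded by a power of $n$, and the subsampling weights $w^{(j)}$ are admissible. By (3.10) and Proposition 3.1(a),

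$$c^T(\tilde\beta_n-\beta_0)=\sum_ja_j\,\mathbf E_Bc^Th(w^{(j)})+o_P(n^{-1/2}).\tag{3.20}$$

Suppose $i_1,\dots,i_k$ take exactly $V$ distinct values. With $(n)_V$ denoting the falling factorial,

$$\mathbf E_B\,w^{(j)}_{i_1}\cdots w^{(j)}_{i_k}=y_j^k\,\frac{(m_j)_V}{(n)_V}=P_{k,V}(y_j),\qquad P_{k,V}(y)=\frac{n^V}{(n)_V}\,y^{k-V}\prod_{i=1}^{V-1}\Big(1-\frac{iy}n\Big).$$

This polynomial has degree $k-1$. For $k\le N$, the absolute values of its coefficients sum to at most 4. Put $\Lambda_{k,V}=\sum_ja_jP_{k,V}(y_j)$. The sum in (3.20) equals

$$\sum_{|\tau|\le N}\sum_\pi\Lambda_{k,V}\,U_{\tau,\pi}(\mathbf 1),\tag{3.21}$$

where $U_{\tau,\pi}$ refers to the diagram of $c^TF_\tau$. Note that $\Lambda_{1,1}=1$.

In case (b) the degree is less than $K$, so $\Lambda_{k,V}=P_{k,V}(0)$. This is 0 for $V<k$ and at most 2 for $V=k$.

In case (a), the remainder formula for Lagrange interpolation gives, for $t\ge K$,

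$$|\eta_t|=\binom tK\zeta^{t-K}\prod_jy_j\quad\text{for some }\zeta\in[0,Y].$$

Hence $|\eta_K|\ge1$, $|\eta_t|\le(2Y)^t$ and $|\Lambda_{k,V}|\le4(2Y)^k$.

In both cases $|\Lambda_{k,V}|\le C^k$. Lemma 3.2(a) bounds the sum of the norms over partitions, so (3.8) applies to (3.21) with $4^k$ replaced by $(4C)^k$. Consequently,

$$c^T(\tilde\beta_n-\beta_0)=n^{-1}\sum\ell_i+\tilde b_n+o_P(n^{-1/2}),$$

$$\tilde b_n=\sum_ja_jb(w^{(j)})=\sum_{|\tau|\le N}\sum_\pi\Lambda_{k,V}\,\omega_\pi(\mathbf 1)\,t_{\tau,\pi}.$$

Thus (3.19) holds if and only if $\tilde b_n=o(n^{-1/2})$.

In case (b), $\Lambda_{k,V}=0$ for $V<k$, while $t_{\tau,\pi}=0$ for $V=k$ by (3.3). So $\tilde b_n=0$.

In case (a), suppose $p=o(n^{1-1/(2K)})$. Then $\rho\le n^{-1/(9K)}$. By Lemma 3.2(a), the trees with $k\ge5K$ contribute $O(\rho^{5K})=o(n^{-1/2})$. Each of the finitely many other terms is of one of three kinds.

- If $V=k$, the term vanishes.
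- If $1\le k-V<K$, then $\eta_{k-V}=0$, and all coefficients of $P_{k,V}$ other than that of $y^{k-V}$ are $O(n^{-1})$. So the term is $O(n^{-1})$.
- If $k-V\ge K$, the term is $O((p/n)^K)=o(n^{-1/2})$ by (3.3).

This proves sufficiency. Conversely, take $r=K$ in (3.17). Since $M_2(w^{(j)})=y_j$,

$$|\tilde b_n|=|\eta_K|\,Q_K\ge\{(p-1)/n\}^K.$$

So the condition on $p$ is necessary. The last assertion of the theorem follows from (3.13). $\square$

3.4. *A limit on all methods.* Theorem 3.3(b) holds along every sequence of regular models. It is therefore uniform over models with given $L$ and $\gamma$. We now show that the exponent $400\gamma$ in (3.1) cannot be replaced by a number below $2\gamma-4$, whatever estimator is used. The argument adapts the bump construction for finitely smooth functionals; see Nemirovski (2000) and Koltchinskii and Zhilova (2021).

THEOREM 3.4. *Let $\gamma>2$ and $p(\log n)^{2\gamma-4}/n\to\infty$. There are functions $f=f_n$ and finite sets $\mathcal M_n$ such that the models of Example* 2.2 *with $\mu_0\in\mathcal M_n$ satisfy* (2.5)–(2.8) *with a common $L$, and*

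$$\liminf_n\ \inf_T\ \max_{\mu_0\in\mathcal M_n}P\big[\,|T-c^T\beta_0|\ge n^{-1/4}/2\,\big]\ge1/2,$$

*where the infimum is over all estimators.*

PROOF. Let $\Omega(x)=\exp\{1-1/(1-|x|^2)\}$ for $|x|<1$, and $\Omega(x)=0$ otherwise. Fix $|x|<1$ and a unit vector $v$, and put $a=1-|x|^2$. For complex $|t|\le a/6$ we have $a-2tx^Tv-t^2=a(1+\zeta)$ with $|\zeta|\le1/2$. Then $\mathrm{Re}\,(1+\zeta)^{-1}\ge2/3$. Cauchy's estimate and the inequality $y^de^{-y}\le d!$ give

$$|D^d\Omega(x)[v,\dots,v]|\le e\,d!\,(6/a)^de^{-2/(3a)}\le e\,9^d(d!)^2.$$

By polarization, $\|D^d\Omega\|\le C^{d+1}(d!)^2$ in every dimension.

Put $y=\log n/\{4(\gamma-2)\}$ and $\varepsilon=y^{-(\gamma-2)}$. By comparison of volumes, the ball of radius $\varepsilon$ about 0 in $\mathbb R^{p-1}$ contains $2^{p-1}$ points at mutual distances at least $\varepsilon/2$. Label them $\mu_u$, $u\in\{0,1\}^{p-1}$. They form $\mathcal M_n$.

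Let $u$ be uniformly distributed and $\mu_0=\mu_u$. The mutual information between $u$ and the data is at most the average Kullback–Leibler divergence from the law with $\mu_0=0$. It is therefore at most $n\varepsilon^2/2$. The bits of $u$ are independent, so some bit $u_j$ has mutual information at most $n\varepsilon^2/\{2(p-1)\}$ with the data. This tends to 0. By Fano's inequality, every estimator of $u_j$ errs with probability at least $1/2-o(1)$.

The law of the data does not depend on $f$, so we may now choose

$$f(\mu)=n^{-1/4}\sum_uu_j\,\Omega\{4(\mu-\mu_u)/\varepsilon\}.$$

The summands are nonzero on disjoint open balls. Also

$$n^{-1/4}\varepsilon^{-d}=(y^de^{-y})^{\gamma-2}\le(d!)^{\gamma-2}.$$

Hence $\|D^df\|\le C^{d+1}(d!)^\gamma$, and the models are regular with a common $L$. Finally, $c^T\beta_0=f(\mu_u)=n^{-1/4}u_j$. An estimate with error below $n^{-1/4}/2$ determines $u_j$, and the result follows. $\square$

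REMARK 4. Suppose $p/n^{2/3}\to\infty$. Choose $\varepsilon\le1$ with $\varepsilon^2=o(p/n)$ and $n^{1/2}\varepsilon^3\to\infty$, and use bumps of height $\varepsilon^3$ in the same proof. Then $f$ has three bounded derivatives, but no estimator is uniformly root-$n$ consistent. This is the known barrier for finite smoothness. It shows that some smoothness beyond the three derivatives assumed by Lin et al. (2024) is needed to pass their exponent $2/3$.
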